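# The noncommutative minimal model program for flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every rational homogeneous variety $X=G/P$, we lift Iritani's quantum cohomology central charge to a holomorphic family of stability conditions over all of $H^2(X,\mathbf C)$. The family is geometric near the large volume limit. Near the irregular singularity it decomposes $\mathcal D^b(X)$ according to the quantum spectrum. We also show that, on an arbitrary Fano variety, the existence of a lift near the irregular singularity already forces such a decomposition. Both results come from a maximum principle for stable objects.

## 1. Introduction

Dubrovin's conjecture and its refinements [GGI, SS] predict that the Stokes data of the quantum connection of a Fano variety $X$ come from a semiorthogonal decomposition of $\mathcal D^b(X)$. The noncommutative minimal model program (NMMP) of Halpern-Leistner [HL] proposes a reason. Solutions of the quantum differential equation should be central charges of Bridgeland stability conditions, and the decomposition should appear when these stability conditions degenerate.

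Section 2 develops complex analytic tools for families of stability conditions. Section 3 uses them to derive the decomposition from the existence of the family. Sections 4 and 5 construct the family for $G/B$ and then for $G/P$.

### Recollection of the NMMP

Let $\mathcal Z^\tau_w$ be the quantum cohomology central charge [Ir], where $\tau\in H^2(X,\mathbf C)$ and $w$ lies in the universal cover of $\mathbf C^*$. Let $\Sigma_\tau$ be the set of eigenvalues of $c_1(X)\star_\tau$. We call $\varphi\in\mathbf R$ *admissible* if the numbers $\operatorname{Im}(-e^{-\mathtt i\varphi}\lambda)$, $\lambda\in\Sigma_\tau$, are distinct, and we order $\Sigma_\tau$ by these numbers. Karube, Robotis and Zuliani [KRZ, Conj. 2] conjecture that, for suitable parameters, $\mathcal Z^\tau_w$ has a lift $\sigma^\tau_w\in\operatorname{Stab}(X)$ with three properties.

**(A)** As $w\to0$ along an admissible ray, $\sigma^\tau_w$ is quasi-convergent in the sense of [HLJR] and induces a decomposition $\langle\mathcal D_\lambda:\lambda\in\Sigma_\tau\rangle$. A limit semistable $E\in\mathcal D_\lambda$ has $\mathcal Z^\tau_w(E)\sim C_E\,w^{\dim X/2}e^{-\lambda/w}$ with $C_E\ne0$.

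**(B)** Varying $(\tau,\varphi)$ changes the decomposition by mutations.

**(C)** The lift extends over an isomonodromic deformation and reaches the geometric region as $|w|$ increases.

### Results

**Theorem A** (= Theorem 5.4). *Let $X=G/P$. Then $\mathcal Z^\tau_w$ has a holomorphic lift $\sigma^\tau_w$, defined for all $\tau\in H^2(X,\mathbf C)$ and all $w$, with the following properties.*

1. *For each $\tau$, the stability condition $\sigma^\tau_w$ is geometric when $|w|\gg0$.*
2. *For each $\tau$ and each admissible $\varphi$ there is a decomposition $\mathcal D^b(X)=\langle\mathcal D_\lambda:\lambda\in\Sigma_\tau\rangle$ lifting the Stokes decomposition of $H^\bullet(X)$. For small $w\in\mathbf R_{>0}e^{\mathtt i\varphi}$, every $\sigma^\tau_w$-stable object lies in one of the factors.*
3. *Along a path in $(\tau,\varphi)$ on which $|\Sigma_\tau|$ is constant, these decompositions change by mutations.*
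4. *If $\star_\tau$ is semisimple, then* (A) *holds.*

*Hence* (A), (B) *and* (C) *hold, with $\tau$ varying in $H^2(X,\mathbf C)$, whenever the small quantum cohomology of $X$ is generically semisimple.*

The last hypothesis holds for complete flag varieties of every type [Ko]. It also holds for all minuscule and cominuscule varieties [CMP2], in particular for Grassmannians and quadrics.

**Theorem B** (= Theorem 3.4). *Let $X$ be any Fano variety and let $\varphi$ be admissible. Suppose that $\mathcal Z^\tau_w$ has a holomorphic lift on $\{0<|w|<\delta,\ |\arg w-\varphi|<\pi\}$. Then there is a decomposition $\mathcal D^b(X)=\langle\mathcal D_\lambda:\lambda\in\Sigma_\tau\rangle$ whose factors contain all stable objects for small $w\in\mathbf R_{>0}e^{\mathtt i\varphi}$. If $c_1(X)\star_\tau$ has simple spectrum, the decomposition is a full exceptional collection, and both* (A) *and Gamma conjecture II hold.*

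Theorem B assumes nothing about $\mathcal D^b(X)$ or about the rationality of the Stokes data. The lift in Theorem A is produced by the following result.

**Theorem C** (= Theorem 2.5). *Every connected component of a space of stability conditions is a Stein manifold. Consequently, a lift over a connected tube domain extends over its convex hull.*

We do not construct lifts for general Fano varieties. When $\star_\tau$ is not semisimple, we do not prove quasi-convergence inside the factors.

### Overview

Each wall of the ample cone of $G/B$ corresponds to a $\mathbf P^1$-bundle. We first construct a lift deep in the ample cone. We then continue it through each wall, in the direction of the negative simple root, keeping the base of the bundle large. The convex hull of these regions is the whole space, so Theorem C supplies the rest. The family on $G/P$ is a limit in which the fibres of $G/B\to G/P$ collapse.

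### Related work

The case of $\mathbf P^1$ is in [HL], and Zuliani [Zu] treats $\mathbf P^n$ near $w=0$. For Grassmannians and quadrics, [KRZ] lifts the central charge for small $w$ using Gamma conjecture II. The geometric region is reached there after moving isomonodromically away from small quantum cohomology, or after changing the fundamental solution. Theorem A needs neither change.

Gamma conjecture II is known for Grassmannians, quadrics, toric Fano varieties and del Pezzo surfaces; see [HKLS]. For $G/B$ it follows from Theorems A and B. Our starting point at large volume is the existence theorem of Li [Li, LLL+]. Other borrowed ingredients are credited where they are used.

## Notation and conventions

Varieties are smooth and projective over $\mathbf C$, and $n=\dim X$. We write $H^\bullet(X)$ for even cohomology, $\deg$ for the complex degree and $\langle\,,\rangle$ for the Poincaré pairing. Stability conditions $\sigma=(Z,\mathcal P)$ satisfy the support property for a map $v:K_0\to\Lambda$ to a lattice. On $X$ this lattice is the image of the Chern character. The distance between slicings is $d$, and the mass is $m$. The *stable factors* of an object are the Jordan–Hölder factors of its Harder–Narasimhan factors. The letters $C,c$ denote positive constants.

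Put $a=-\tau$, $q^d=e^{-a\cdot d}$ and $\operatorname{Ch}=(2\pi\mathtt i)^{\deg}\operatorname{ch}$. The canonical solution of the quantum differential equation and its central charge are given by
$$\partial_D\Phi_a=D\star\Phi_a\quad(D\in H^2),\qquad \Phi_a(E)=(1+O(q))\,e^a\,\widehat\Gamma_X\operatorname{Ch}(E),\qquad Z_a=\langle\Phi_a,1\rangle .$$
By homogeneity, $\mathcal Z^\tau_w=(2\pi)^{n/2}Z_{-\tau+c_1\log w}$, so it suffices to lift $Z_a$. We have $\Phi_a(E\otimes L)=\Phi_{a+2\pi\mathtt ic_1(L)}(E)$. A lift is *periodic* if $\sigma_{a+2\pi\mathtt ic_1(L)}$ is the pullback of $\sigma_a$ under $\otimes L$ for every line bundle $L$.

## 2. Maximum principles for stability conditions

In this section $\mathcal D$ is any triangulated category. A stable object stays stable under small deformations, so an extremal stable object can be studied by differentiating its central charge.

### 2.1. Bridgeland stability conditions

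We use the following two facts [Br, Thm. 7.1 and Lem. 6.4].

**(D)** Suppose $|W(E)-Z(E)|\le\theta|Z(E)|$ for all $\sigma$-stable $E$, where $\theta\le1/10$. Then $W$ lifts, continuously in $W$, to some $\sigma'$ with $d(\sigma,\sigma')\le\theta$. Every $\sigma'$-semistable $E$ has $m_\sigma(E)\le(1+O(\theta))|W(E)|$.

**(U)** If $\sigma$ and $\sigma'$ have the same central charge and $d(\sigma,\sigma')<1$, they are equal.

In particular, a path converges if its central charges converge and it has a uniform support constant.

**Lemma 2.1.** *Fix $\sigma$ and $M>0$. For $\sigma'$ near $\sigma$, the following hold for objects of mass at most $M$. A $\sigma'$-semistable object is $\sigma$-semistable, and the $\sigma'$-stable factors of an object of $\mathcal P_\sigma(\phi)$ lie in $\mathcal P_\sigma(\phi)$.*

*Proof.* The $\sigma$-semistable objects of bounded mass have finitely many classes, so their phases form a discrete periodic set. Take $d(\sigma,\sigma')$ less than a quarter of its smallest spacing. ∎

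Thus stability is open. Along a smooth path, the one-sided derivatives of $\log m(E)$ and $\pi\phi^\pm(E)$ are convex combinations of, respectively,
$$\operatorname{Re}\frac{\dot Z(A)}{Z(A)}\quad\text{and}\quad\operatorname{Im}\frac{\dot Z(A)}{Z(A)},\qquad A\text{ a stable factor of }E.\tag{2.1}$$

**Definition 2.2.** Let $\Gamma>1$. We say that $\sigma$ is *split with gap $\Gamma$* along a semiorthogonal decomposition if every stable object lies in a factor, and if $\operatorname{Hom}(A,A')=0$ whenever $A,A'$ are stable objects of different factors with $\phi(A')<\phi(A)+\Gamma$.

Such a $\sigma$ restricts to each factor, and the stable factors of an object are those of its components. If $2d(\sigma,\sigma')<\Gamma-1$, then $\sigma'$ is split along the same decomposition. Indeed, among the $\sigma$-stable factors of a $\sigma'$-stable object there are no extensions between different factors of the decomposition, so only one factor occurs.

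**Lemma 2.3.** *Let $\sigma_x$ be a continuous family over a compact space $K$. Let $F:K\times\Lambda_{\mathbf C}\to[-\infty,\infty)$ be continuous, with convex sublevel sets in the second variable, and let $\eta>0$. Among pairs $(x,E)$ with $E$ $\sigma_x$-semistable, the function*
$$F\big(x,v(E)/Z_x(E)\big)-\eta\log|Z_x(E)|$$
*attains its maximum at a pair with $E$ stable. The same holds if $v(E)$ is confined to a subspace that is preserved on passing to stable factors.*

*Proof.* The vectors $v(E)/Z_x(E)$ are bounded, so a maximizing sequence has bounded mass. After passing to a subsequence its class is constant, and Lemma 2.1 shows that the maximum is attained. The vector $v(E)/Z_x(E)$ is a convex combination of the corresponding vectors of the stable factors of $E$, and these factors are no heavier than $E$. ∎

### 2.2. Hartogs extension

**Proposition 2.4.** *Let $\sigma_x$ be a holomorphic family, and let $N_x$ be a holomorphic family of linear maps from $\Lambda_{\mathbf C}$ to a normed space. Then*
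$$G(x)=\log\sup\{\|N_xv(E)\|/|Z_x(E)|:E\text{ is }\sigma_x\text{-semistable}\}$$
*is plurisubharmonic.*

*Proof.* By (D), $e^G$ is continuous. On a closed disc, apply Lemma 2.3 to $F(x,v)=\log\|N_xv\|+h(x)+\epsilon|x|^2$, with $h$ harmonic. The maximum is not interior. Otherwise $E$ would remain stable nearby, and a strictly subharmonic function would have a local maximum. Letting $\eta,\epsilon\to0$ shows that $G+h$ attains its maximum on the boundary. ∎

**Theorem 2.5.** *Every connected component of $\operatorname{Stab}_\Lambda(\mathcal D)$ is Stein. If $\Omega\subset\mathbf R^r$ is open and connected, every holomorphic map $\Omega+\mathtt i\mathbf R^r\to\operatorname{Stab}_\Lambda(\mathcal D)$ extends to $\operatorname{conv}(\Omega)+\mathtt i\mathbf R^r$.*

*Proof.* A component is a Riemann domain over $\operatorname{Hom}(\Lambda,\mathbf C)$. By the solution of the Levi problem [DG], it suffices to extend a holomorphic map from a Hartogs figure
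$$\{|z|<1,\ |z'|<\epsilon\}\cup\{1-\epsilon<|z|<1,\ |z'|<1\}$$
to the polydisc. Its central charge extends. Suppose the map itself extends to $\{|z|<1,\ |z'|<r\}$ with $r<1$. By Proposition 2.4, the support constant for $|z|\le1-\epsilon/2$ is bounded by its maximum on the compact set $\{|z|=1-\epsilon/2,\ |z'|\le r\}$. By (D) we can therefore increase $r$.

The second claim follows by embedding the component in $\mathbf C^N$ and applying Bochner's tube theorem [Hö]. ∎

### 2.3. A derivative estimate

The next lemma is modelled on the rescaling arguments of Brody and Zalcman.

**Lemma 2.6.** *Let $\sigma_z$ be holomorphic near the closed unit ball of $\mathbf C^r$, and let $N\ge2$. Suppose that every $\sigma_z$-semistable $E$ satisfies $|\partial^\alpha Z_z(E)|\le K\max_{|\beta|<N}|\partial^\beta Z_z(E)|$ for $|\alpha|=N$. Then every $\sigma_0$-semistable $E$ satisfies $|\partial^\beta Z_0(E)|\le C|Z_0(E)|$ for $|\beta|<N$, where $C=C(r,N,K)$.*

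*Proof.* For $A\ge1$ put $\nu=A/(1-|z|^2)$, and set
$$f_\beta=\partial^\beta Z(E)/Z(E),\qquad g_\beta=\nu^{-|\beta|}f_\beta,\qquad F=\sum_{0<|\beta|<N}|g_\beta|^2 .$$
We must bound the least $A$ for which $F\le1$ on all semistable pairs. If this $A$ exceeds $1$, then $\sup F=1$. Lemma 2.3 with small $\eta$ gives an interior maximum at which $E$ is stable and $F\ge1/2$.

At this point $\Delta F\le0$. This gives $\nu^{-|\beta|-1}|\partial_jf_\beta|\le C/A$. Since $\partial_jf_\beta=f_{\beta+e_j}-f_\beta f_{e_j}$, we obtain
$$g_\beta=\prod_jg_{e_j}^{\beta_j}+O(1/A)\qquad(|\beta|\le N).$$
The hypothesis gives $|g_{Ne_j}|\le K/A$. Hence every $g_\beta$ with $\beta\neq0$ is $O(A^{-1/N})$, which contradicts $F\ge1/2$ when $A$ is large. ∎

## 3. Semiorthogonal decompositions from irregular singularities

In this section we prove a general splitting theorem and apply it to Fano varieties.

### 3.1. The splitting theorem

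**Setup 3.1.** Let $U$ be a finite dimensional vector space, and let $A(t)\in\operatorname{End}(U)$ be holomorphic at $t=\infty$. Suppose the distinct eigenvalues of $A(\infty)$ satisfy $\operatorname{Im}u_1<\dots<\operatorname{Im}u_k$, and let $U_j$ be the generalized eigenspaces. Let $\sigma_t$ be a holomorphic family on $\{|t|>t_0,\ |\arg t|<\pi\}$. Suppose $Z_t=\ell\circ\Phi_t$, where $\ell\in U^*$ and $\Phi_t:\Lambda_{\mathbf C}\to U$ solves $\Phi'=A\Phi$. Finally, suppose that for large $t$ in each closed subsector,
$$\|\Phi_t(E)\|\le C|Z_t(E)|\quad\text{for all }\sigma_t\text{-semistable }E.\tag{3.1}$$

We recall the sectorial splitting lemma [Ba, §8.1]. For each $m\in\{-1,0,1\}$, the solution space has a decomposition $\bigoplus_jV^m_j$ with the following properties on a sector $|\arg t-m\pi|\le\pi/2+\epsilon$. The space of values $V_j^m(t)$ tends to $U_j$, and the nonzero solutions in $V^m_j$ have norm $\exp(\operatorname{Re}(u_jt)+o(t))$. The *Stokes decomposition* is $V_j:=V^0_j$. We call $E$ *pure of type $j$* if $\Phi(E)\in V_j$.

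**Theorem 3.2.** *In Setup 3.1 there is a semiorthogonal decomposition $\mathcal D=\langle\mathcal D_1,\dots,\mathcal D_k\rangle$ with $\Phi(\mathcal D_j)\subset V_j$. For real $s\gg0$, the stability condition $\sigma_s$ is split along it with gap at least $cs$. For $0\ne E\in\mathcal D_j$,*
$$\log m_s(E)=s\operatorname{Re}u_j+o(s),\qquad \pi\phi^\pm_s(E)=s\operatorname{Im}u_j+o(s).\tag{3.2}$$

*Proof.* Choose a small $\gamma>0$ with $\arg(u_j-u_i)\in[3\gamma,\pi-3\gamma]$ for $i<j$. We work in the sector $|\arg t|\le\pi-\gamma/2$. For semistable $E$ put $x=\Phi_t(E)/Z_t(E)$ and $\bar u=\ell(Ax)=Z'(E)/Z(E)$. Then
$$x'=(A-\bar u)x .$$
By (3.1), $\bar u$ is bounded. By (2.1), the mass of a fixed object grows at most exponentially, and every nonzero object has mass at least $e^{-C_0|t|}$.

**Step 1: approximate purity.** Let $K$ be the convex hull of the eigenvectors $e$ of $A(\infty)$ with $\ell(e)=1$ and $\|e\|\le C$. We claim that $\operatorname{dist}(x,K)\to0$ as $t\to\infty$ in $|\arg t|\le\pi-\gamma$, uniformly in $E$.

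Otherwise there are pairs $(t_i,E_i)$ with $t_i\to\infty$ and $x_i\to x_\infty\notin K$. Use a Hermitian norm, and choose $p$ with $\|x_\infty-p\|>\max_{e\in K}\|e-p\|$. On the disc $|t-t_i|^2\le|t_i|$, apply Lemma 2.3 to
$$\|x-p\|^2-M|t-t_i|^2/|t_i|,$$
with $M$ large and fixed and $\eta=\eta_i$ very small. We obtain an interior maximum with $\|x-p\|\ge\|x_\infty-p\|-o(1)$. Taking the Laplacian there gives $\|x'\|^2\le M/|t_i|$. A limit of these vectors $x$ is therefore an eigenvector in $K$, which contradicts the choice of $p$.

**Step 2: the extreme components are aligned.** Put $V_{\le b}=\bigoplus_{j\le b}V_j$. This flag is the filtration by growth along $\arg t=-\pi/2$, so it is also the flag defined by the $V_j^{-1}$. Hence $V_{\le b}(t)\to U_{\le b}$ on a neighbourhood of $-\pi\le\arg t\le\gamma$. Choose a holomorphic gauge $T(t)\to1$ that carries the flag $U_{\le b}$ to the flag $V_{\le b}(t)$.

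For $\Phi(E)\in V_{\le b}$, let $y$ be the $U_b$-component of $T^{-1}x$, and put $\rho=\ell(y)$. If $N$ is the nilpotent part of $A(\infty)$, then
$$y'=(u_b-\bar u+N+o(1))\,y .$$
Use the norm $\|y\|_\delta=\sum_m\delta^{-m}\|N^my\|$, in which $N$ has norm at most $\delta$. The $U_b$-components of points of $K$ satisfy $\|y\|_\delta\le C_1\rho$, with $C_1$ independent of $\delta$. For $0<\epsilon\le\gamma$ put $\beta=\sin\epsilon/(2C_1)$ and
$$F=\beta\|y\|_\delta+\cos\epsilon\,|\operatorname{Im}\rho|-\sin\epsilon\operatorname{Re}\rho .$$
Let $\mathfrak c=\{-\pi+\gamma\le\arg\le\gamma/2\}$. We claim that, for small $\delta$ and then large $s$,
$$F\le0\quad\text{whenever }t\in s+\mathfrak c,\ E\text{ is semistable, and }\Phi(E)\in V_{\le b}.\tag{3.3}$$

Inequality (3.3) gives $\|y\|_\delta\le2C_1\operatorname{Re}\rho$. So if $y(E)=0$, then $y$ vanishes on all stable factors of $E$. Arguing by descending induction on $b$, we may therefore assume that the condition $\Phi(E)\in V_{\le b}$ passes to stable factors.

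Suppose (3.3) fails. By Lemma 2.3, the function
$$\log\max(F,0)-\eta\log|Z_t(E)|-2\eta C_0|t|$$
has a maximum on $s+\mathfrak c$ at a stable pair with $F>0$. On $K$ we have $F\le-\rho\sin\epsilon/2$, so Step 1 gives $y=o(1)$. This is impossible if $b=1$. If $b>1$, it places $\bar u$ within $o(1)$ of the convex hull of $u_1,\dots,u_{b-1}$.

Both directions $(1\pm\mathtt i\tan\epsilon)/(u_b-\bar u)$ then lie in $\mathfrak c$ and have bounded length. Along them,
$$\dot y=(1\pm\mathtt i\tan\epsilon)y+O(\delta)\|y\|_\delta .$$
Choose the sign for which the rotation increases $|\operatorname{Im}\rho|$. Up to $O(\delta)\|y\|_\delta$, the right derivative of $F$ is at least
$$\beta\|y\|_\delta+(\cos\epsilon-\sin\epsilon\tan\epsilon)|\operatorname{Im}\rho|+\sin\epsilon\,(|\operatorname{Re}\rho|-\operatorname{Re}\rho)\ \ge\ \beta\|y\|_\delta .$$
For $\delta\ll\beta$, it follows that $\log F$ increases at a rate at least $c\beta$. The other two terms change at a rate $O(\eta)$. For small $\eta$ this contradicts maximality, which proves (3.3).

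The same argument applies to $V_{\ge a}$ on the conjugate cone. Write $Z(E)=\sum_jZ_j(E)$ according to the Stokes decomposition. Let $a\le b$ be the least and greatest indices of nonzero components of $\Phi(E)$, and call $[a,b]$ the *range* of $E$. Put $\theta_j=\arg(Z_j/Z)$. We have shown that, given $\epsilon$, for large $t$ with $|\arg t|\le\gamma/4$ every semistable $E$ satisfies
$$Z_j\neq0,\qquad|\theta_j|\le2\epsilon,\qquad|Z_j'/Z_j-u_j|\le\epsilon\qquad(j=a,b).\tag{3.4}$$
Moreover, the ranges of its stable factors lie in $[a,b]$.

**Step 3: exact purity.** We claim that for every $M_0$ and all $s\gg0$, each $\sigma_s$-stable object of mass at most $e^{M_0s}$ is pure. Suppose not. Put $\kappa=1/(20\epsilon)$ and
$$g=\sum_{j=a,b}\big(\kappa|\theta_j|+\kappa^2\theta_j^2\big)\in[0,1/2),\qquad \Psi=g-(b-a)-\log|Z_t(E)|-M|t-s|^2/s .$$
Consider $\Psi$ on the pairs with $|t-s|\le\gamma s/8$ and $E$ semistable, indecomposable and impure. As in Lemma 2.3, it attains a maximum. If $M$ is large in terms of $M_0$, the maximum is interior. The last two terms of $\Psi$ have first and second derivatives in $t$ bounded independently of $\epsilon$ and $s$. We choose $\epsilon$ small in terms of this bound, and examine a maximizing $E$.

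*Case 1: $E$ is stable.* By (3.4), $|\nabla(\theta_b-\theta_a)|\ge c$. Hence $\Delta g\ge c\kappa^2$, so $\Psi$ is strictly subharmonic and has no local maximum.

*Case 2: $E$ is not stable and has an impure stable factor.* If some impure factor has smaller range, it has larger $\Psi$. If there are two impure factors, one has at most half the mass of $E$, and it has larger $\Psi$ because $\log2>1/2$. Otherwise there is exactly one impure factor, and it has the same range. Removing the pure factors subtracts nonnegative multiples of $Z(E)$ from $Z_a(E)$ and $Z_b(E)$. This does not decrease $|\theta_a|$ or $|\theta_b|$, and it decreases the mass. Again $\Psi$ increases.

*Case 3: all stable factors of $E$ are pure.* Then $g=0$. Since $E$ is indecomposable, two factors $A,A'$ of different types have a nonsplit extension $0\to A\to E_0\to A'\to0$. The object $E_0$ is also a maximizer. By Lemma 2.1 it remains semistable on the side where $\phi(A)<\phi(A')$. On that side $|\theta_a|+|\theta_b|=\pi(\phi(A')-\phi(A))$ grows at a rate at least $c$. So $g$ grows at a rate at least $c\kappa$, and $\Psi$ increases.

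Each case is contradictory, which proves the claim.

**Step 4: the decomposition.** Fix $s_0\gg0$. Let $\mathcal D_j^\circ$ consist of the objects whose $\sigma_s$-stable factors all have type $j$. By Lemma 2.1 and Step 2, this condition is open and closed in $s\ge s_0$, so it does not depend on $s$. By Step 1, $\bar u=u_j+o(1)$ uniformly on semistable objects of type $j$. Thus (2.1) gives (3.2) on $\mathcal D_j^\circ$. Comparing phases gives $\operatorname{Hom}^\bullet(\mathcal D^\circ_j,\mathcal D^\circ_i)=0$ for $i<j$.

By Step 3, the stable factors of any fixed object are eventually pure. Hence the extension closures $\mathcal D_j$ of the $\mathcal D^\circ_j$ form a semiorthogonal decomposition. The $\mathcal D_i$-component of an object is filtered by its factors of type $i$ in order of decreasing phase, so it is nonzero if there is such a factor. Therefore $\mathcal D_j=\mathcal D_j^\circ$.

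At $s_0$, morphisms between semistable objects do not decrease phase. After that, the slicings of the $\mathcal D_j$ move with the speeds $\operatorname{Im}u_j/\pi+o(1)$. This gives the gap $cs$. Once the gap exceeds $1$, the stable factors of the components of any object can be reordered by phase. So every stable object lies in one factor. ∎

### 3.2. Application to Fano varieties

Fix $\tau$ and an admissible $\varphi$, and put $t=e^{\mathtt i\varphi}/w$. Let $\gamma$ run through a homogeneous basis of $H^\bullet(X)$ containing $1$. The functions $t^{-\deg\gamma}\langle\Phi_{-\tau+c_1\log w},\gamma\rangle$ solve a system as in Setup 3.1, with eigenvalues $-e^{-\mathtt i\varphi}\lambda$. We call it the *quantum system*.

**Proposition 3.3.** *Suppose a lift satisfies* (3.1) *for the quantum system and $\star_\tau$ is semisimple. Then* (A) *holds.*

*Proof.* By [GGI, Prop. 2.5.1], the map $w^{-n/2}e^{\lambda/w}\Phi_t$ converges on $V_\lambda$ to an isomorphism onto the eigenspace. Restrict $\sigma_t$ to $\mathcal D_\lambda$ and rescale it by $w^{-n/2}e^{\lambda/w}$. The central charges now converge, and (3.1) gives a uniform support constant. So the rescaled path converges to some $\sigma_\lambda\in\operatorname{Stab}(\mathcal D_\lambda)$.

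The limit semistable objects are the $\sigma_\lambda$-semistable ones. Limit Harder–Narasimhan filtrations are obtained by refining the semiorthogonal decomposition. For a limit semistable object, $\log m+\mathtt i\pi\phi=-\lambda/w+\frac n2\log w+\text{const}+o(1)$. This gives both quasi-convergence and the asymptotic formula. ∎

**Theorem 3.4.** *Let $X$ be Fano, and suppose $\mathcal Z^\tau_w$ has a holomorphic lift on $\{0<|w|<\delta,\ |\arg w-\varphi|<\pi\}$. Then the lift is split along a decomposition $\langle\mathcal D_\lambda:\lambda\in\Sigma_\tau\rangle$ for small $w\in\mathbf R_{>0}e^{\mathtt i\varphi}$, and* (3.2) *holds. We allow zero factors. If $c_1\star_\tau$ has simple spectrum, then each factor is generated by an exceptional object, and* (A) *and Gamma conjecture II hold.*

*Proof.* Work over the ring of germs holomorphic at $t=\infty$. The derivatives of the coordinate $\langle\Phi,1\rangle$ span a submodule of the free module spanned by all the coordinates. By Nakayama's lemma, the first $N$ derivatives, starting with the zeroth, form a basis for some $N$. So $(Z,Z',\dots,Z^{(N-1)})$ solves a companion system that is holomorphic at $\infty$. It is a quotient of the quantum system, so its leading eigenvalues are among the $-e^{-\mathtt i\varphi}\lambda$. Lemma 2.6 on unit discs gives (3.1), and Theorem 3.2 applies.

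Suppose the spectrum is simple. Then $1$ is a cyclic vector, and the companion system is equivalent to the quantum system. Each $v(\mathcal D_\lambda)$ has rank at most one. Hence a nonzero $\mathcal D_\lambda$ has a finite length heart $\mathcal A$.

For a simple $S\in\mathcal A$, let $I_S$ be its injective hull in $\operatorname{Ind}\mathcal A$. Since $\mathcal D_\lambda$ is saturated [BvdB], the functor $\operatorname{Hom}(\mathcal H^0(-),I_S)$ is represented by an object $J_S$. We have $\chi(S',J_S)=\delta_{SS'}$ for simple $S'$, so there is only one simple object.

Let $e$ be the top degree of $\operatorname{Ext}^\bullet(S,S)$, and let $i\le j$ be the extreme cohomological degrees of $J_S$. Then $\operatorname{Hom}^\bullet(S,J_S)=\mathbf C$ is nonzero in degrees $i$ and $j+e$. Hence $e=0$, and $S$ is exceptional.

We have found a full exceptional collection, so its classes span $H^\bullet(X)$ and no factor is zero. Each class $\widehat\Gamma_X\operatorname{Ch}(S)$ spans its Stokes line and has self-pairing $1$. Up to shifts, this is Gamma conjecture II. Proposition 3.3 gives (A). ∎

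## 4. Construction of stability conditions on $G/B$

In this section we lift $Z_a$ on $Y=G/B$, where $G$ is semisimple and simply connected. We identify weights with line bundles and with their first Chern classes. Write $\varpi_j$ for the fundamental weights, $\alpha_j$ for the simple roots, and $\rho=\sum\varpi_j$.

The root $\alpha_i$ gives a $\mathbf P^1$-bundle $\pi_i:Y\to B_i$. Put $H_i=\rho-\varpi_i$, which is very ample on $B_i$. Put also $\mathcal V=\pi_{i*}\varpi_i$ and $y=\alpha_i/2$. The bundle $\mathcal V$ is globally generated of rank two. The ring $H^\bullet(B_i)$ is generated by $y^2$ and the $\varpi_j$ with $j\ne i$.

### 4.1. The large volume region

A vector bundle $\mathcal W$ has *displacement at most $\epsilon$* if $\mathcal P(\phi)\otimes\mathcal W\subset\mathcal P[\phi-\epsilon,\phi+\epsilon]$ for all $\phi$. Arguments of the following kind appear in [Li, LLL+].

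**Lemma 4.1.** *Let $\sigma$ be a stability condition on $X$. Let $H$ be a globally generated line bundle such that $H^{\pm1}$ has displacement at most $\epsilon<1$.*

1. *Tensoring with $H$ preserves $\mathcal P(\ge\phi)$, and tensoring with $H^{-1}$ preserves $\mathcal P(\le\phi)$.*
2. *If $H$ is ample, every vector bundle $\mathcal W$ has displacement at most $C_{\mathcal W}\,\epsilon$.*
3. *If $H$ is very ample and $X$ is homogeneous, then $\sigma$ is geometric.*

*Proof.* (1) A Koszul complex exhibits $H$ as an iterated extension of the objects $H^{-m}[m]$, $m\ge0$. The second assertion follows by adjunction.

(2) Both $\mathcal W$ and $\mathcal W^\vee$ are summands of bounded complexes of sums of powers of $H$, placed in degrees $\le0$. These give the lower and the upper bound respectively.

(3) Let $A$ be a stable subobject of the first Harder–Narasimhan factor of $\mathcal O_x$, and let $Q$ be the cone of $A\to\mathcal O_x$. If a section of $H$ vanishes at $x$, the induced map $A\to A\otimes H$ factors through $Q\otimes H[-1]$. It is therefore zero by comparison of phases. Thus $A$ is supported at $x$. It is a simple object with no negative self-extensions, so it is a shift of $\mathcal O_x$. The phase is independent of $x$ because connected groups fix stability conditions [Po, Thm. 3.5.1]. ∎

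Let $X$ be $Y$ or some $B_i$. For $R>0$ put
$$Z^0_a(E)=\int_Xe^a\operatorname{Ch}(E),\qquad\|E\|_a=\sum_mR^m\,\big\|(e^a\operatorname{Ch}E)_{n-m}\big\| .$$
Let $\mathcal L$ run through the fundamental line bundles on $X$, together with $\mathcal V$ if $X=B_i$. For a multi-index $k$, put $\mathcal W_k=\bigotimes\operatorname{Sym}^{k_{\mathcal L}}\mathcal L$ and $L_k=\bigotimes(\det\mathcal L)^{k_{\mathcal L}}$. The next lemma is a uniform version of the full support property [Ch].

**Lemma 4.2.** *Let $\sigma$ have central charge $\int_Xu\,e^a\operatorname{Ch}$ for a fixed unit $u\in H^\bullet(X)$. Suppose that $\mathcal W_k\otimes L_k^{-m}$ has displacement at most $1/10$ for $0\le k_{\mathcal L}\le\epsilon R$ and $0\le m\le n+1$. If $\epsilon R$ is large, then $\|E\|_a\le C(\epsilon)|Z(E)|$ for all semistable $E$.*

*Proof.* Let $r=\operatorname{rk}\mathcal W_k$. General maps $\mathcal O^{\operatorname{rk}\mathcal L}\to\mathcal L$ and their adjugates induce maps $\mathcal W_k\otimes L_k^{-1}\to\mathcal O^r\to\mathcal W_k$. The composite is multiplication by a section of $L_k$. Make $n+1$ such choices whose sections have no common zero.

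Let $E\in\mathcal P(\phi)$. By the Koszul complex, the map $(E\otimes\mathcal W_k\otimes L_k^{-1})^{n+1}\to E\otimes\mathcal W_k$ is an epimorphism in the heart $\mathcal P(\phi-\frac12,\phi+\frac12]$. It factors through $E^{(n+1)r}$. Hence $|Z(E\otimes\mathcal W_k)|\le2(n+1)r\,|Z(E)|$.

Up to a fixed unit, $\operatorname{Ch}(\mathcal W_k)/r$ is a polynomial in the $k_{\varpi_j}$ and $k_{\mathcal V}+1$ whose coefficients of degree $m$ span $H^{2m}(X)$. This follows from the character formula for $\operatorname{Sym}^k\mathcal V$. A polynomial of bounded degree that is bounded on the lattice points of a cube of side $\epsilon R$ has coefficients of degree $m$ of size $O(R^{-m})$. The estimate follows. ∎

**Proposition 4.3.** *Let $\mathfrak K=\{H_i\}$ if $X=B_i$. If $X=Y$, let $\mathfrak K$ be any compact convex set of ample real classes containing $\rho$. There are $R_0,c,C$ such that $Z^0_a$ has a periodic lift on*
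$$\{a:\|\operatorname{Re}a-R\omega\|<cR\text{ for some }\omega\in\mathfrak K,\ R>R_0\},$$
*and its semistable objects satisfy $\|E\|_a\le C|Z^0_a(E)|$. The same holds for $Z_a$. These stability conditions are geometric.*

*Proof.* Put $H=H_i$ or $H=\rho$. By [Li] and [LLL+, §6], there is a continuous family of stability conditions for $\operatorname{Re}z\gg0$ with central charges $\int u\,e^{zH}\operatorname{Ch}$, in which $z\mapsto z+2\pi\mathtt i$ is induced by $\otimes H$. It is restricted from projective space, and $u$ is a constant multiple of the inverse Todd class of the normal bundle.

The charge is a polynomial in $z$. Lemma 2.6 on discs of radius $R/2$, where $R=\operatorname{Re}z$, shows that $H^{\pm1}$ has displacement $O(1/R)$. Symmetric powers are summands of tensor powers, so Lemmas 4.1(2) and 4.2 give the estimate. By (D), we can deform the charge to $Z_a^0$ for $\|a-RH\|<cR$. By (U), the result is compatible with twisting by the $\varpi_j$, and so it extends periodically in all imaginary directions. This proves the case $\mathfrak K=\{H\}$.

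Now let $X=Y$, and suppose the claim holds for a compact convex subset $\mathfrak K'\subset\mathfrak K$. Take $\operatorname{Re}a=R\omega$ with $\omega\in\mathfrak K'$. Lemma 2.6 on the line $a+\mathbf C\omega$ gives $d(\sigma_a,\sigma_{a+2\pi\mathtt is\omega})\le C_n|s|/R$, with $C_n$ depending only on $n$.

Given $k$, choose $s=O_{\mathfrak K}(k)$ and a line bundle $L$ at bounded distance from $s\omega$ such that $L-k\varpi_j$ is nef. By Lemma 4.1(1), the displacement of $\varpi_j^{\pm k}$ is at most that of $L^{\pm1}$. This is $O_{\mathfrak K}(k/R)+o(1)$ as $R\to\infty$. After increasing $R_0$, Lemma 4.2 thus gives a constant $C$ that depends only on $\mathfrak K$. By (D), the claim extends to a neighbourhood of $\mathfrak K'$ whose size depends only on $\mathfrak K$. Finitely many steps exhaust $\mathfrak K$.

Finally, $Z_a(E)-Z^0_a(E)=O(1/R)\|E\|_a$, so (D) also gives the lift of $Z_a$. The last claim is Lemma 4.1(3). ∎

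### 4.2. Gluing stability conditions

We need a variant of the gluing of Collins and Polishchuk [CP]; compare [Ka, EH]. It allows the two sets of phases to overlap.

**Lemma 4.4.** *Let $\mathcal D=\langle\mathcal D_1,\mathcal D_2\rangle$ and $\sigma_j\in\operatorname{Stab}(\mathcal D_j)$. Let $0<\gamma<1$, and suppose $\operatorname{Hom}(\mathcal P_1(\phi_1),\mathcal P_2(\phi_2))=0$ whenever $\phi_2<\phi_1+\gamma$. There is a unique $\sigma$ with $Z=Z_1\oplus Z_2$ and $\mathcal P_j(\phi)\subset\mathcal P(\phi)$, and it depends continuously on $(\sigma_1,\sigma_2)$. If $E\in\mathcal P(\phi)$, its components $E_j$ have phases within $1-\gamma$ of $\phi$, and*
$$m(E_1)+m(E_2)\le C(\gamma)|Z(E)|.\tag{4.1}$$

*Proof.* Suppose first that $\sigma$ has charge $Z$ and satisfies $\mathcal P_j(\phi)\subset\mathcal P[\phi-\eta,\phi+\eta]$ with $\eta\le\gamma/5$. We show that (4.1) holds and that one can take $\eta=0$.

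For every $\theta$, the hypothesis gives a triangle $E^{>\theta}\to E\to E^{\le\theta}$ that truncates $E_2$ at phase $\theta$ and $E_1$ at phase $\theta+1-\gamma$. Here $E^{>\theta}\in\mathcal P(>\theta-\eta)$ and $E^{\le\theta}\in\mathcal P(\le\theta+1-\gamma+\eta)$. If $E\in\mathcal P(\phi)$, rotating the triangle gives $\phi^+(E^{>\theta})\le\phi\le\phi^-(E^{\le\theta})$ for the nonzero terms. Therefore
$$E_2\in\mathcal P_2[\phi-1+\gamma-\eta,\ \phi+\eta],\qquad E_1\in\mathcal P_1[\phi-\eta,\ \phi+1-\gamma+\eta].\tag{4.2}$$

When both terms are nonzero, their phases lie in an interval of length $1-\gamma+2\eta<1$. So $|Z(E^{>\theta})|\le C|Z(E)|$ for all $\theta$. The difference $Z(E^{>\theta})-Z(E^{>\theta+\gamma/2})$ is a sum of charges of factors of the $E_j$, with phases in an interval of length $1-\gamma/2$. Their total mass is thus $O(|Z(E)|)$. Summing over $O(1/\gamma)$ values of $\theta$ gives (4.1).

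Let $A\in\mathcal P_2(\phi)$ have $\sigma$-Harder–Narasimhan factors $F_k$. By (4.2), for each $j$ all the components $(F_k)_j$ lie in one heart of $\mathcal D_j$. Since $A_1=0$, all the $(F_k)_1$ vanish. The first factor is then a subobject of $A$ in a heart of $\sigma_2$, so its phase is at most $\phi$. Since $Z(A)$ has phase $\phi$, we get $A\in\mathcal P(\phi)$. The same argument applies to $\mathcal D_1$.

To construct $\sigma$, first increase the phases of $\sigma_2$ by $3$. Then $\mathcal P_1(\phi)\oplus\mathcal P_2(\phi)$ is a slicing. Now rotate $\sigma_2$ back. By (4.1) and (D), this can be done in steps of uniform size, and the argument above restores $\eta=0$ after each step. The same reasoning gives continuity. Uniqueness follows from (4.2) and (U). ∎

The next lemma identifies glued stability conditions with those of Proposition 4.3.

**Lemma 4.5.** *Let $\sigma,\sigma'\in\operatorname{Stab}(Y)$ have the same central charge, and suppose $H_i^{\pm1}$ has displacement less than $1$ for both. Suppose $\sigma$ is geometric. Suppose that, on every fibre $F$ of $\pi_i$, the sheaves $\mathcal O_F(-1)$ and $\mathcal O_F$ are $\sigma'$-semistable, of phases $\phi_1<\phi_2<\phi_1+1$ independent of $F$. Then $\sigma'$ is an even shift of $\sigma$.*

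*Proof.* Write $E(k)=E\otimes H_i^k$. By [Po, Cor. 2.2.2], a stability condition restricts to a smooth divisor $D$ if tensoring with $\mathcal O_D$ preserves each $\mathcal P(\ge\phi)$. An object of $D$ is then semistable exactly when its pushforward is. So $\sigma$ and $\sigma'$ restrict to $\pi_i^{-1}(S)$ for every $S\subset B_i$ obtained by successive smooth hyperplane sections.

On a fibre both restrictions are geometric. They are thus determined by the central charge and the phase of a point [Ok]. After one even shift, they agree on all fibres. We show that they agree on $\pi_i^{-1}(S)$ by induction on $\dim S$.

Let $T\in\mathcal P'(\psi)$, and let $T\to A$ be the map to its last $\sigma$-factor. Suppose $\phi(A)<\psi-1$. Let $D$ be the preimage of a smooth hyperplane section of $S$. Then $T\otimes\mathcal O_D$ lies in $\mathcal P'(\ge\psi)$, hence in $\mathcal P(\ge\psi)$ by induction. By Lemma 4.1(1), $\operatorname{Hom}^{\le1}(T\otimes\mathcal O_D,A(-k))=0$ for $k\ge0$. So the equation of $D$ induces isomorphisms between all the spaces $\operatorname{Hom}(T,A(-k))$, $k\ge0$, and these are nonzero.

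By Serre duality, their duals for $k\gg0$ are the spaces $H^0(S,\mathcal F(k))$, for a coherent sheaf $\mathcal F\ne0$ that does not depend on $D$. Hence every smooth hyperplane section misses the support of $\mathcal F$, which is false. We conclude that $\mathcal P'(>\theta+1)\subset\mathcal P(>\theta)$. The same holds with $\sigma$ and $\sigma'$ exchanged.

We finish as in [FLZ]. Let $E\in\mathcal P(\theta-1,\theta]$, and let $T$ be its $\sigma'$-truncation to phases $>\theta$. The two inclusions give $T\in\mathcal P'(\theta,\theta+1]\cap\mathcal P(\theta-1,\theta]$. The central charges agree, so $T=0$. By symmetry the slicings coincide. ∎

### 4.3. Crossing the walls of the ample cone

Let $I$ be a set of simple roots, with Levi subgroup $L$, positive roots $R_I^+$ and their sum $2\rho_I$. Let $W^I$ be the set of minimal coset representatives. For $w=w'u$ with $w'\in W^I$ and $u\in W_I$, put $\ell_I(w)=\ell(u)$. The Schubert classes $\xi_w$ satisfy the quantum Chevalley formula [FW]:
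$$D\star\xi_w=\sum_{\ell(ws_\beta)=\ell(w)+1}\langle D,\beta^\vee\rangle\,\xi_{ws_\beta}+\sum_{\ell(ws_\beta)=\ell(w)+1-\langle2\rho,\beta^\vee\rangle}\langle D,\beta^\vee\rangle\,q^{\beta^\vee}\xi_{ws_\beta}.$$
Give $q^d\xi_w$ the *weight* $\langle2\rho_I,d\rangle+\ell_I(w)$. This is a coarsening of the filtration of Leung and Li [LL].

**Lemma 4.6.** *The terms with $\beta\in R^+_I$ raise the weight by one, and they act on $u$ by the Chevalley formula of $L/B_L$. The other terms do not raise the weight. If $w\in W^I$ and a quantum term with $\beta\notin R_I^+$ preserves the weight, then $\langle\alpha,\beta^\vee\rangle\in\{0,-1\}$ for all $\alpha\in R^+_I$, and the value is $-1$ exactly when $ws_\beta\alpha<0$.*

*Proof.* The first assertion is immediate. A classical term with $\beta\notin R_I^+$ increases $\ell(w')$, so it does not increase $\ell_I$.

Consider a quantum term with $\beta\notin R_I^+$. We have $\langle2\rho,\beta^\vee\rangle=\sum\langle\alpha,\beta^\vee\rangle$, summed over the inversions $\alpha$ of $s_\beta$. The length condition therefore forces two things. Every inversion $\alpha\ne\beta$ of $s_\beta$ has $\langle\alpha,\beta^\vee\rangle=1$, and every inversion of $s_\beta$ is an inversion of $w$. It suffices to show that, for $\alpha\in R_I^+$,
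$$[ws_\beta\alpha<0]+\langle\alpha,\beta^\vee\rangle\le[w\alpha<0],$$
where a bracket is $1$ if the condition holds and $0$ otherwise. This is clear if $\langle\alpha,\beta^\vee\rangle\le0$. Otherwise $\alpha$ and $-s_\beta\alpha$ are both inversions of $s_\beta$, and both sides equal $1$. ∎

Fix $i$, and write $\pi=\pi_i$ and $a=a'+zy$ with $a'\in H^2(B_i,\mathbf C)$. Put $\zeta=e^{-z/2}$, so that $\zeta^2=q_i$. For small $\kappa>0$ and large $R$, define the *wall region*
$$T_i=\{\|\operatorname{Re}a'-RH_i\|<1,\ \operatorname{Re}z<\kappa R+1\}.$$
Below, $K_\nu$ is the modified Bessel function. It is even in $\nu$, so $K_{2y}$ takes values in $H^\bullet(B_i)$.

**Lemma 4.7.** *For $a\in T_i$ with $|\operatorname{Im}z|\le2\pi$ and for $A\in\mathcal D^b(B_i)$,*
$$Z_a(\pi^*A)=\int_{B_i}2K_{2y}(2\zeta)\,e^{a'}\widehat\Gamma_{B_i}\operatorname{Ch}(A)+O\big(e^{-cR}|K_0(2\zeta)|\,\|A\|_{a'}\big).$$
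*The same holds for $\langle\Phi_a(\pi^*A),\pi^*\gamma\rangle$, with $\gamma$ inserted in the integral.*

*Proof.* Let $\Phi^0$ be the solution obtained by setting $q_j=0$ for $j\ne i$ in the factor $1+O(q)$. The corresponding product is $H^\bullet(B_i)$-linear, with $y\star y=y^2+\zeta^2$. Hence
$$\Phi^0_a(\pi^*A)=e^{a'}\widehat\Gamma_{B_i}\operatorname{Ch}(A)\,(\partial_zf+yf),\qquad \partial_z^2f=(y^2+\zeta^2)f .$$
As $\zeta\to0$ we have $f\sim\pi_*(e^{zy}\Gamma(1+2y))=\Gamma(2y)\zeta^{-2y}+\Gamma(-2y)\zeta^{2y}$. Thus $f=2K_{2y}(2\zeta)$.

Take $I=\{i\}$ and $\mu=\max(1,|\zeta|)$, and give $\xi_w$ the norm $\mu^{\ell_I(w)}$. At the point $a+rH_i$, $r\ge0$, the operator $H_i\star-H_i\cup$ has norm $O(e^{-cR-r})$. For $|\zeta|\ge1$ this is Lemma 4.6. For $|\zeta|\le1$ it holds because $\kappa$ is small.

Since $e^{-rH_i}\Phi_{a+rH_i}\to\Phi^0_a$ as $r\to\infty$, Gronwall's inequality gives $\|\Phi_a-\Phi_a^0\|\le Ce^{-cR}\|\Phi^0_a\|$ on each class. By Lemma A.1, $\|\Phi_a^0(\pi^*A)\|\le\mu R^C|K_0(2\zeta)|\,\|A\|_{a'}$. The functional $\langle-,\pi^*\gamma\rangle$ has norm $O(1/\mu)$, and the result follows. ∎

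**Theorem 4.8.** *The charge $Z_a$ has a periodic lift on all of $H^2(Y,\mathbf C)$.*

*Proof.* Put $\ell=1+\max(0,\operatorname{Re}z)$. On $T_i\cap\{|\operatorname{Im}z|\le2\pi\}$, Lemmas 4.7 and A.1 show that the charge $Z_a(\pi^*-)/2K_0(2\zeta)$ differs from $Z^0_{a'}$ by $O(\kappa^2+1/R)\|\cdot\|_{a'}$. By Proposition 4.3 and (D), it lifts to some $\eta_a\in\operatorname{Stab}(B_i)$. The same estimates show that $H_i^{\pm1}$ has displacement $O(1/R)$ for $\eta_a$, and that
$$d(\eta_a,\eta_{a-2\pi\mathtt i\varpi_i})=O(1/R)\qquad(0\le\operatorname{Im}z\le2\pi).$$
The constants do not depend on small $\kappa$. By Lemma 4.1, $\eta_a$ is geometric and $\mathcal V$ has displacement $O(1/R)$.

For $0\le\operatorname{Im}z\le2\pi$, consider
$$\mathcal D^b(Y)=\langle\pi^*\mathcal D^b(B_i)\otimes\varpi_i^{-1},\ \pi^*\mathcal D^b(B_i)\rangle .$$
Give the two factors the stability conditions $2K_0(2e^{\pi\mathtt i}\zeta)\cdot\eta_{a-2\pi\mathtt i\varpi_i}$ and $2K_0(2\zeta)\cdot\eta_a$. Their charges sum to $Z_a$. Morphisms between the factors are given by $\operatorname{Hom}(A_1,A_2\otimes\mathcal V)$. By Lemma A.1(3), they increase phase by at least
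$$\delta(z)-O(1/R)\ge c/(2\ell),$$
provided $\kappa$ is small. Lemma 4.4 now gives a lift on this strip.

Choose $\mathfrak K$ to contain the ample classes $H_i+\kappa\alpha_i/2$ for all $i$, and take $R$ large. At $\operatorname{Re}z=\kappa R$, compare the glued lift with that of Proposition 4.3. For the glued lift, $H_i^{\pm1}$ has displacement at most $1-c/(2\ell)+O(1/R)<1$ by Lemma 4.4. The sheaves $\mathcal O_F(-1)$ and $\mathcal O_F$ are semistable, with phase difference in $(0,1)$. By Lemma 4.5, the two lifts agree at this point after an even shift of the glued one. They then agree on their connected overlap.

The large volume lift is periodic. So the glued lift and its translates by $2\pi\mathtt i\varpi_i$ agree along the connected boundaries of the strips, and they define a lift on $T_i$. The $T_i$ are pairwise disjoint. We have therefore lifted $Z_a$ over a connected tube whose base contains rays in the directions $\rho$ and $-\alpha_i$ for all $i$. The convex hull of this base is the whole space. Theorem 2.5 extends the lift, and periodicity persists by the identity theorem. ∎

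## 5. Verification of the conjecture for $G/P$

In this section we pass from $Y$ to $X=G/P$ by collapsing the fibres of $\pi:Y\to X$. Let $I$ be the set of simple roots of $P$, and let $\sigma_a$ be the lift on $Y$. We may assume $I\neq\emptyset$ in §5.2 and §5.3, since otherwise no limit is needed.

### 5.1. Global estimates

For $\gamma\in H^\bullet(Y)$ and real $x$, put
$$G_\gamma(x)=\log\sup\{|\langle\Phi_a(E),\gamma\rangle|/|Z_a(E)|:\operatorname{Re}a=x,\ E\text{ is }\sigma_a\text{-semistable}\}.$$

**Lemma 5.1.** *Put $\nu=1+\max_j|q_j|^{1/2}$. For homogeneous $\gamma$ we have $G_\gamma\le\deg\gamma\cdot\log\nu+C$. The function $G_\gamma$ is convex and non-increasing in dominant directions. If $\gamma\in\pi_i^*H^\bullet(B_i)$, it is also non-increasing in the direction $-\alpha_i$.*

*Proof.* We have $\partial_D\langle\Phi,\gamma\rangle=\langle\Phi,D\star\gamma\rangle$, each $q_j$ has degree $2$, and divisors generate $H^\bullet(Y)$. By induction on degree, the numbers $\nu^{-\deg\gamma}\langle\Phi,\gamma\rangle$ are bounded combinations of the $\nu^{-|\beta|}\partial^\beta Z$ with $|\beta|\le\dim Y$. Conversely, each such scaled derivative, of any fixed order, is a bounded combination of those numbers. Lemma 2.6 on balls of radius $1/\nu$ gives the first claim.

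By Proposition 2.4 and periodicity, $G_\gamma(\operatorname{Re}a)$ is plurisubharmonic, so $G_\gamma$ is convex. A convex function that is bounded above on one ray is non-increasing in that direction everywhere. The first claim gives boundedness in dominant directions. Lemma 4.7 and (4.1) give boundedness on $T_i\cap\{\operatorname{Re}z\le0\}$. ∎

### 5.2. Collapsing the fibres

Let $a_0\in H^2(Y,\mathbf C)$ have $\langle a_0,\alpha_i^\vee\rangle\in\mathbf R$ for $i\in I$. Put
$$a(t)=a_0-2\rho_I\log t,\qquad t=se^{\mathtt i\psi}.$$
Then $q_i$ is a positive multiple of $t^2$ for $i\in I$, and the other $q_j$ are constants times nonpositive integer powers of $t$. The functions $t^{-\deg\gamma}\langle\Phi_{a(t)},\gamma\rangle$ solve a system that is holomorphic at $\infty$, and (3.1) holds by Lemma 5.1. The leading eigenvalues are the $-\lambda$, where $\lambda$ runs through the spectrum of $c_1\star$ on $L/B_L$. So Theorem 3.2 applies for generic $\psi$.

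In the Schubert basis, this operator $c_1\star$ is a nonnegative irreducible matrix. By the Perron–Frobenius theorem, it has a simple eigenvalue $T>0$ that exceeds the real parts of all the others. The corresponding character $\chi$ of the quantum ring is positive on Schubert classes.

**Proposition 5.2.** *For small generic $\psi$, the factor attached to $T$ is $\pi^*\mathcal D^b(X)$.*

*Proof.* Put $h(E)=\limsup_{s\to\infty}s^{-1}\log m_{a(t)}(E)$. By (2.1) and Lemma 5.1, $h(E)$ is locally Lipschitz in $(a_0,\psi)$, uniformly in $E\ne0$. By (3.2) and continuity, it takes values in $\{-\operatorname{Re}(\lambda e^{\mathtt i\psi})\}$. So the category
$$\mathcal C=\{E:h(E)\le-T\text{ at }\psi=0\}$$
does not depend on $a_0$, and it is the factor attached to $T$ for small generic $\psi$. It is nonzero because $K_0(Y)$ spans the solution space.

We claim that $\mathcal C\subset\pi_i^*\mathcal D^b(B_i)$ for each $i\in I$. Put $x(r)=rH_i-2\rho_I\log s$. Choose $C_1$ such that $x(r)+\alpha_i\log s$ is dominant for $r\ge C_1\log s$. Lemma 5.1 gives $G_{H_i}(x(0))\le\log s+C$ and $G_{H_i}(x(C_1\log s))\le C$. By convexity,
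$$\exp G_{H_i}(x(r))\le Cs\,e^{-r/C_1}\qquad(0\le r\le C_1\log s).$$

Take $a_0=r_0H_i$ and $\psi<0$. Move from $a(t)$ in the direction $H_i$ until $r=C_1\log s$. Then move within the dominant cone of $B_i$ to the wall region $T_i$, keeping $\zeta=t$ fixed. By (2.1) and Lemma 5.1, this changes $\log m(E)$ by at most $Ce^{-r_0/C_1}s+O(\log s)$.

At the endpoint $\delta(z)\to\infty$, so the stability condition is split along the decomposition used in Theorem 4.8. If $E\notin\pi_i^*\mathcal D^b(B_i)$, its mass there is at least $c|K_0(2e^{\pi\mathtt i}t)|=e^{2s\cos\psi+o(s)}$. For large $r_0$ this gives $h(E)>0$, which proves the claim.

The functor $\pi^*\pi_*$ is the composite of the $\pi_i^*\pi_{i*}$ along a reduced word for the longest element of $W_I$. Hence $\mathcal C\subset\pi^*\mathcal D^b(X)$. By periodicity and independence of $a_0$, the category $\mathcal C$ is invariant under $\operatorname{Pic}(X)$. So $\mathcal C$ and its orthogonal in $\mathcal D^b(X)$ have no sheaf Ext groups between them, and their supports are disjoint. Since $X$ is connected, the orthogonal is zero. ∎

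### 5.3. The limiting central charge

From now on $a_0=a'\in H^2(X,\mathbf C)$. The quantum parameters of $L/B_L$ at $t=1$ are then all equal to $1$. Fix a small generic $\psi$. Let $c(t)$ be the central charge of $\mathcal O_{L/B_L}$ at $-2\rho_I\log t$.

**Proposition 5.3.** *For $A\in\mathcal D^b(X)$ and $\gamma\in H^\bullet(X)$, we have, locally uniformly in $a'$,*
$$c(t)^{-1}\langle\Phi^Y_{a(t)}(\pi^*A),\pi^*\gamma\rangle\longrightarrow\langle\Phi^X_{a'}(A),\gamma\rangle\qquad(s\to\infty).$$

*Proof.* Put $p_w=c(t)^{-1}t^{-\ell_I(w)}\langle\Phi^Y_{a(t)}(\pi^*A),\xi_w\rangle$. Define $p^0_w$ in the same way from the solution $\Phi^0$ obtained by setting $q_j=0$ for $j\notin I$.

Let $D$ be ample on $X$. By Lemma 4.6, the coefficients of the equation for $p$ along $a'+rD$ converge as $s\to\infty$, and the quantum terms are uniformly $O(e^{-r})$. Integrating from $r=\infty$, as in Lemma 4.7, gives $p=M_tp^0$, where $M_t$ converges to an invertible matrix.

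Again by Lemma 4.6, the vectors $c(t)p$ and $c(t)p^0$ solve systems in $t$ that are holomorphic at $\infty$. Their leading term is $-c_1\star$ for $L/B_L$, acting on the index $u$. By Proposition 5.2 and Lemma 5.1, both vectors have norm at most $e^{-T\operatorname{Re}t+o(s)}$. So both lie in the Stokes summand attached to $T$. Thus, for $w\in W^I$ and $u\in W_I$,
$$p_{wu}=\chi(\xi_u)\,p_w+o(\|p\|),\qquad p^0_{wu}=\chi(\xi_u)\,p^0_w+o(\|p^0\|).\tag{5.1}$$

We next compute $p^0_w$ for $w\in W^I$. The fibrewise quantum ring of $\pi$ is the base change to $H^\bullet(X)$ of the equivariant quantum ring of $L/B_L$ for the adjoint group of $L$. Hence
$$\pi_*\Phi^0_{a(t)}(\pi^*A)=f_t\cdot e^{a'}\widehat\Gamma_X\operatorname{Ch}(A),$$
where $f_t(\lambda)$ is the equivariant central charge of $\mathcal O_{L/B_L}$. It is a $W_I$-invariant function of the equivariant parameter $\lambda$, and $f_t(0)=c(t)$.

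Chow's equivariant mirror theorem for the Gamma class [Cho, §1.2], applied to each simple factor of $L$, gives
$$f_t(\lambda)=\int_{\mathbf R^N}e^{-tW(x)+\langle\lambda,\mu(x)\rangle}dx .$$
Here $\mu$ is affine linear, and $W$ is a positive combination of exponentials of linear forms with a unique, nondegenerate minimum $x_0$. By Laplace's method, $f_t(\lambda)/f_t(0)\to e^{\langle\lambda,\mu(x_0)\rangle}$. Invariance under $W_I$ forces $\mu(x_0)=0$. Therefore $p^0_w\to\langle e^{a'}\widehat\Gamma_X\operatorname{Ch}A,\xi_w\rangle$. By (5.1), $p^0$ converges, and so $p$ converges to some $p^\infty$.

It remains to identify the equation for $(p^\infty_w)_{w\in W^I}$. The quantum terms that survive in the limit are those described in Lemma 4.6. By the Peterson–Woodward comparison formula [Wo], they correspond exactly, with the same coefficients, to the quantum terms of $D\star\xi_w$ on $X$. A term $q^d\xi_{w'}$ on $X$ corresponds to $q^{\beta^\vee}\xi_{w'u}$, where $u$ has inversion set $\{\alpha\in R^+_I:\langle\alpha,\beta^\vee\rangle=-1\}$.

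Such a class $\xi_u$ is a product of Seidel classes of the simple factors of $L$. At $q=1$ it acts by a permutation of the Schubert basis [CMP1, Thm. 1]. Since $\chi(\xi_u)>0$, we get $\chi(\xi_u)=1$. By (5.1), $(p^\infty_w)_{w\in W^I}$ solves the quantum differential equation of $X$ along $a'+rD$. It has the same asymptotics as $\Phi^X(A)$ at $r=\infty$, so the two agree. ∎

### 5.4. Proof of the main theorem

**Theorem 5.4.** *On $X=G/P$, the charge $Z_a$ has a periodic lift over all of $H^2(X,\mathbf C)$, and this lift has properties* (1)–(4) *of Theorem A.*

*Proof.* Let $a'$ vary in a ball. At its centre, $\sigma_{a(t)}$ is split with gap $cs$ for $s\gg0$, and $\pi^*\mathcal D^b(X)$ is one of the factors. By Lemma 5.1,
$$G_{\pi^*\gamma}(\operatorname{Re}a'-2\rho_I\log s)\quad\text{is non-increasing in }s.\tag{5.2}$$
Taking $\gamma$ to be a divisor shows that $\sigma_{a(t)}$ moves a distance $O(1)$ as $a'$ varies in the ball. So for large $s$ it is split along the same decomposition on the whole ball.

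Restrict $\sigma_{a(t)}$ to $\mathcal D^b(X)$ and divide its central charge by $c(t)$. By Proposition 5.3, the charges converge to $Z^X_{a'}$. The same proposition and (5.2) give a uniform support constant. Hence the stability conditions converge, locally uniformly in $a'$, to a periodic lift $\sigma^X_{a'}$.

The bounds (5.2) pass to the limit. Since $c_1(X)+2\rho_I=2\rho$, Lemma 5.1 gives, for $|t|\ge1$ and locally uniformly in $\tau$,
$$|\langle\Phi^X_{a'}(E),\gamma\rangle|\le C|t|^{\deg\gamma}|Z_{a'}(E)|\qquad(a'=-\tau-c_1\log t,\ E\text{ semistable}).\tag{5.3}$$
When $\operatorname{Re}a'$ is nef, the same quotient is bounded by a constant.

(1) Every derivative of $Z$ of order $n+1$ is a sum of terms $q^d\langle\Phi,\gamma\rangle$ with $d\ne0$. On semistable objects it is therefore $O(\max_j|q_j|)\,|Z|$. If all the $q_j$ are small, Lemma 2.6 on a large ball shows that a very ample line bundle has displacement less than $1$. Now apply Lemma 4.1(3).

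(2) and (4) follow from (5.3), Theorem 3.2 and Proposition 3.3.

(3) Fix $(\tau_0,\varphi_0)$ on the path, not necessarily admissible. By (2.1) and (5.3), the growth rates in (3.2) of the mass and extreme phases of an object are locally Lipschitz in $(\tau,\varphi)$, uniformly in the object. Group the eigenvalues according to the value of $\operatorname{Im}(-e^{-\mathtt i\varphi_0}\lambda)$ at $\tau_0$. Phase growth shows that the subcategory generated by the factors in one group is the same for all nearby admissible parameters on the path. Mass growth shows that its filtration by $\operatorname{Re}(-e^{-\mathtt i\varphi_0}\lambda)$ is also the same. These real parts are distinct within a group.

Now sort each group by mutating heavier factors through lighter ones. This preserves the filtration, and the sorted decomposition is determined by the filtration. So all nearby decompositions are mutation equivalent, and (3) follows by compactness.

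Finally, suppose the small quantum cohomology is generically semisimple. For (C), take as deformation space a small neighbourhood of a generic $\tau$ in $H^2(X,\mathbf C)$, together with a narrow sector of admissible directions. Then (C) follows from (1), (3) and (4). ∎

### 5.5. Epilogue: future directions

By Theorem B, the decomposition predicted for a Fano variety follows once the lift exists near $w=0$. By Theorem C, it suffices to construct the lift on a connected tube whose base has full convex hull. It would be interesting to know which other Fano varieties arise as limits from a variety whose extremal contractions give such a tube. It also remains to describe the stability conditions on a non-semisimple factor $\mathcal D_\lambda$ as $w\to0$.

## Appendix A. Asymptotic estimates

Put $\zeta=e^{-z/2}$ and $\ell=1+\max(0,\operatorname{Re}z)$, and let $y$ be nilpotent.

**Lemma A.1.** *The following hold for $|\operatorname{Im}z|\le2\pi$.*

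1. *$K_0(2\zeta)\ne0$.*
2. *$K_{2y}(2\zeta)/K_0(2\zeta)=1+\sum_{m\ge1}c_m(z)y^{2m}$ with $c_m=O(\ell^{2m})$. If $\operatorname{Im}z\ge0$, then $c_m(z)-c_m(z-2\pi\mathtt i)=O(\ell^{2m-1})$. Also $\partial_zK_{2y}(2\zeta)=O(\max(1,|\zeta|)\,\ell^C|K_0(2\zeta)|)$.*
3. *For $\operatorname{Im}z\ge0$, put $\delta(z)=\frac1\pi\big(\arg K_0(2\zeta)-\arg K_0(2e^{\pi\mathtt i}\zeta)\big)$, where $\arg K_0=0$ on the positive axis. Then $\delta\ge c/\ell$. Moreover, $\delta\to0$ as $\zeta\to0$, and $\pi\delta=4|\operatorname{Im}\zeta|+\pi/2+o(1)$ as $\zeta\to\infty$.*

*Proof.* Claim (1) follows from [Wa, §15.7] and the identity $K_0(e^{\pm\pi\mathtt i}x)=K_0(x)\mp\pi\mathtt iI_0(x)$.

As $\zeta\to0$, the coefficient of $y^{2m}$ in $2K_{2y}(2\zeta)$ is a real polynomial in $z$ of degree $2m+1$, up to an exponentially small error. As $\zeta\to\infty$, we have $2K_\nu(2\zeta)=\sqrt{\pi/\zeta}\,e^{-2\zeta}(1+O(1/\zeta))$, uniformly for $\nu$ near $0$. These expansions and compactness give (2). They also give (3) outside a compact set.

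It remains to show that $\delta>0$. The function $h=-\arg K_0(2\zeta)$ is harmonic on the upper half-plane. It vanishes on the positive axis, tends to $0$ at the origin, and is positive on the negative axis. At infinity it equals $2\operatorname{Im}\zeta+\frac12\arg\zeta+o(1)$. So $h>0$ off the positive axis, and $\pi\delta=h(\bar\zeta)+h(e^{\pi\mathtt i}\zeta)>0$. ∎
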